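\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\title{Gorenstein varieties on the Noether line in odd dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\bC}{{\mathbb C}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\hX}{\widehat X}
\newcommand{\tX}{\widetilde X}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{op}[thm]{Open problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}
\numberwithin{equation}{section}
\begin{abstract}
For every odd $n\ge5$, we describe by equations the canonical models of all Gorenstein minimal $n$-folds of general type with $K^n=\frac{n+1}{n}p_g-\frac{n^2+1}{n}$ and $K^n>2$. They arise from bigraded deformations of monomial curves whose semigroup is symmetric of genus $\frac{n+1}{2}$. For $n=5,7,9$ we determine exactly which semigroups occur. The number of deformation types at each point of this line tends to infinity with $n$.
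\end{abstract}
\maketitle

\section{\bf Introduction}

Minimal surfaces of general type satisfy $K^2\ge 2p_g-4$, and Horikawa \cite{Hor} classified those for which equality holds. One would like to have both results in higher dimensions.

In dimension $3$ both are now available. Kobayashi \cite{Kob} found examples with $K^3=\frac43p_g-\frac{10}3$. The corresponding inequality was proved for Gorenstein minimal $3$-folds by Chen--Chen \cite{CC}, and later for all $3$-folds of general type (see \cite{CCJ,CHJ}). The extremal $3$-folds were classified by Coughlan--Hu--Pignatelli--Zhang \cite{CHPZ}, following \cite{CH,HZ,CP}. Like Horikawa's surfaces, they are double covers of rational varieties, and they are fibred by curves of genus $2$ as soon as $p_g\ge5$.

For arbitrary $n$-folds the best possible slope is doubly exponentially small \cite{ETW}, so we keep the hypothesis of \cite{CC}. A {\it Gorenstein canonical $n$-fold} is a projective variety with canonical singularities whose canonical divisor is ample and Cartier. These are the canonical models of Gorenstein minimal $n$-folds of general type. For odd $n$ we will see in Theorem \ref{fib} that their invariants lie on or above the line
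\begin{equation}\label{line}
K_X^n=\frac{n+1}{n}\,p_g(X)-\frac{n^2+1}{n},
\end{equation}
which we call the {\it Noether line}. It first appeared in examples of Chen--Lai \cite{CL}. Our purpose is to classify the Gorenstein canonical $n$-folds on it.

Let $S\subset\mathbb Z_{\ge0}$ be a numerical semigroup which is {\it symmetric with Frobenius number $n$}. This means that $s\in S$ if and only if $n-s\notin S$, so that $S$ has $\frac{n+1}2$ gaps. Let $w_1,\dots,w_e$ be its minimal generators and take a minimal homogeneous presentation
$$\bC[S]=\bC[y_1,\dots,y_e]/(h_1,\dots,h_l),\qquad \deg h_k=d_k .$$
Choose integers $\nu\ge1$ and $a_1,\dots,a_{n-1}\ge0$ with $\sum a_i=n\nu+2$. Put $A=\bC[t_0,t_1,x_1,\dots,x_{n-1}]$ and
$$\deg t_0=\deg t_1=(0,1),\quad \deg x_i=(1,\nu-a_i),\quad \deg y_j=(w_j,0).$$

\begin{defn}\label{def}
An {\it $S$-algebra} is a flat $A$-algebra
$$R=A[y_1,\dots,y_e]/(h_1+p_1,\dots,h_l+p_l),$$
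where $p_k$ has degree $(d_k,0)$ and belongs to the ideal $(x_1,\dots,x_{n-1})$. These equations define a subscheme $\hX(R)$ of a $\bP(1^{n-1},w_1,\dots,w_e)$-bundle over $\bP^1$. We set $X(R)=\operatorname{Proj}\bigoplus_{k\ge0}R_{(k,k\nu)}$.
\end{defn}

We call $S$ a {\it complete intersection} if $l=e-1$. In that case flatness is automatic.

\begin{thm}\label{main}
Let $n\ge5$ be odd. The Gorenstein canonical $n$-folds on the Noether line with $K^n>2$ are exactly the varieties $X(R)$, where $S$ is symmetric with Frobenius number $n$ and $R$ is an $S$-algebra such that $\hX(R)$ has canonical singularities. Their invariants are
$$K^n=(n+1)\nu+2,\qquad p_g=n\nu+n+1.$$
The general fibre of the canonical map is a curve $C$ of genus $\frac{n+1}2$. It carries a point $P$ with $K_C\sim(n-1)P$ and Weierstrass semigroup $S$. The plurigenera of $X(R)$ determine $S$.
\end{thm}

\begin{thm}\label{exist}
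Let $n\ge5$ be odd and $\nu\ge1$. Every complete intersection semigroup with Frobenius number $n$ occurs for some smooth $X(R)$. In particular, canonically polarized manifolds with $K^n=(n+1)\nu+2$ and $p_g=n\nu+n+1$ fall into at least $1+\lfloor\frac{n-1}6\rfloor$ deformation types.
\end{thm}

\begin{cor}\label{low}
For $n=5,7,9$, a canonically polarized $n$-dimensional manifold on the Noether line with $K^n>2$ is a complete intersection in a weighted projective bundle over $\bP^1$, with fibres of one of the following types:
$$\begin{array}{c|l}
n=5& F_{14}\subset\bP(1^4,2,7),\quad F_{12}\subset\bP(1^4,3,4)\\
n=7& F_{18}\subset\bP(1^6,2,9),\quad F_{15}\subset\bP(1^6,3,5),\quad F_{10,12}\subset\bP(1^6,4,5,6)\\
n=9& F_{22}\subset\bP(1^8,2,11),\quad F_{12,14}\subset\bP(1^8,4,6,7).
\end{array}$$
Each type occurs for every $\nu\ge1$. If singularities are allowed, exactly one further semigroup occurs in these dimensions, namely $\langle5,6,7,8\rangle$ for $n=9$.
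\end{cor}

The curve $C$ is hyperelliptic only if $2\in S$. For $n=3$ the only available semigroup is $\langle2,5\rangle$, which accounts for the double covers in that dimension. For $n\ge5$ the canonical fibres never have genus $2$, so the answer to \cite[Question 6.1]{CL} is negative for the canonical fibration. The examples of \cite{CL} do have canonical fibres of genus $2$. Hence the Gorenstein hypothesis cannot be dropped from Theorem \ref{main}.

We do not treat even dimensions or the initial point $K^n=2$. For $n\ge 11$ we do not decide which semigroups other than complete intersections occur.

The proof produces a complete family of pointed integral curves over a scroll. The delicate point is that a Weierstrass semigroup can jump in such a family. We exclude this by showing that the Hodge bundle splits on the linear spaces of the scroll, using the Eisenbud--Schreyer decomposition of its cohomology table. The passage from pointed curves to deformations of monomial curves is Pinkham's idea \cite{Pin}. Cutting down a variety of degree one by successive sections is Fujita's method \cite{Fuj}. For $n=3$, the models $\hX(R)$ are those of Coughlan--Pignatelli \cite{CP}.

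All varieties are complex, and $\bP(V)$ parametrizes rank one quotients of $V$.

\section{\bf Gorenstein varieties of volume one}

\begin{lem}\label{cut}
Let $F$ be an integral projective Cohen--Macaulay scheme of dimension $m$, and $L$ an ample line bundle with $L^m=1$. Then any $j\le m$ linearly independent sections of $L$ cut out an integral Cohen--Macaulay subscheme of codimension $j$.
\end{lem}

\begin{proof}
The zero scheme $D$ of the first section has degree one. So it is irreducible and generically reduced and, being Cohen--Macaulay, it is integral. Since $h^0(\cO_F)=1$, the other sections remain independent on $D$. Now use induction.
\end{proof}

For integers $z_1>\dots>z_r$, put $z_0=+\infty$ and $z_{r+1}=-\infty$, and define
$$\gamma^z_i(k)=\frac1{r!}\prod_{j=1}^r|k-z_j|\quad\text{if } z_i>k>z_{i+1},\qquad \gamma^z_i(k)=0\quad\text{otherwise}.$$
These are the cohomology tables of supernatural bundles, normalized to rank one.

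\begin{thm}[{\cite[Theorem 0.5]{ES}}]\label{ES}
Let $\cG$ be a vector bundle on $\bP^r$. There are finitely many sequences $z$ and rational numbers $c_z>0$ such that $h^i(\cG(k))=\sum_z c_z\gamma^z_i(k)$ for all $i$ and $k$. In particular, $\sum_z c_z=\operatorname{rank}\cG$.
\end{thm}

We also use two standard theorems. By Evans--Griffith \cite{EG}, a bundle $\cG$ of rank $g<r$ on $\bP^r$ is a sum of line bundles if $H^i(\cG(k))=0$ for $0<i<g$ and all $k$. By Koll\'ar \cite[Theorem 2.1]{Kol}, if $\varphi\colon Y\to W$ is a surjection of projective varieties and $Y$ has rational singularities, then each $R^j\varphi_*\omega_Y$ is torsion free and its twists by ample line bundles have no higher cohomology.

\begin{thm}\label{van}
Let $F$ be a Gorenstein canonical variety of even dimension $m\ge4$ with $K_F^m=1$ and $p_g(F)\ge m$. Then $H^i(F,kK_F)=0$ for $0<i<m$ and all $k\in\mathbb Z$.
\end{thm}

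\begin{proof}
Put $q_j=h^j(\cO_F)$. By Kawamata--Viehweg vanishing and Serre duality, it is enough to show that $q_j=0$ for $0<j<m$.

By Lemma \ref{cut}, $m$ independent canonical sections cut out a reduced point $P$. So $F$ is smooth at $P$. Let $\widetilde F$ be the blow-up at $P$, with exceptional divisor $Z$, and put $r=m-1$. The sections define a flat morphism $\varphi\colon\widetilde F\to\bP^r$. Its fibres are the curves $C$ cut out by $m-1$ independent linear combinations of them. These are integral with $\omega_C=\cO_C(mP)$, so they have arithmetic genus $g=\frac m2+1$. Thus $\cG=R^1\varphi_*\cO_{\widetilde F}$ is locally free of rank $g$.

We have $\varphi_*\omega_{\widetilde F}=\cG^\vee\otimes\omega_{\bP^r}$. Koll\'ar's theorem and duality give $H^i(\cG(k))=0$ for $i<r$ and $k<0$. For $i\ge1$ and $k\ge0$, the Leray spectral sequence gives
$$H^i(\cG(k))=H^{i+1}(F,\mathfrak m_P^k\otimes\cO_F(kK_F))=H^{i+1}(F,kK_F).$$
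Hence $\cG(k)$ has intermediate cohomology only for $k=0,1$, and
\begin{equation}\label{table}
h^i(\cG)=q_{i+1},\qquad h^i(\cG(1))=q_{m-1-i}\qquad(0<i<r).
\end{equation}
Moreover $h^r(\cG(1))=1$ and $h^r(\cG(2))=0$. By (\ref{table}), it suffices to prove that $\cG$ is a sum of line bundles.

Suppose $m=4$. Since $h^0(\cO_C(P))=1$ for all fibres, there is an exact sequence of vector bundles
$$0\to\cO(-1)\to\cG\to R^1\varphi_*\cO(Z)\to0.$$
The last term has rank two and surjects onto the line bundle $R^1\varphi_*\cO(4Z)$. So $\cG$ is an iterated extension of line bundles on $\bP^3$, and it splits.

Suppose $m\ge6$ and apply Theorem \ref{ES}. For a sequence $z$ which occurs, the only integers between $z_r$ and $z_1$ that can be missing from $z$ are $0$ and $1$. So $z$ has at most one gap. If it lies between $z_i$ and $z_{i+1}$, we say that $z$ has {\it type $i$}. When only one integer is missing, the value of $\gamma_i^z$ there is $i!(r-i)!/r!$. When both are missing, the values at $0$ and $1$ are $(i+1)!(r-i)!/r!$ and $i!(r-i+1)!/r!$. In every case
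$$\gamma_i^z(0)\le m\binom m{i+1}^{-1},\qquad \gamma_i^z(1)\le m\binom mi^{-1}.$$
Let $\rho_i$ be the sum of the $c_z$ of type $i$. By (\ref{table}),
\begin{equation}\label{cost}
\rho_{j-1}\ge\frac{q_j}m\binom mj,\qquad \rho_{m-1-j}\ge\frac{q_j}m\binom m{j+1}\qquad(2\le j\le m-2).
\end{equation}
A sequence contributing to $h^r(\cG(1))$ has $z_r=2$, because $h^r(\cG(2))=0$. So it is $(r+1,\dots,3,2)$. It has no gap and its coefficient is $h^r(\cG(1))=1$. Therefore
\begin{equation}\label{budget}
\sum_i\rho_i\le g-1=\frac m2 .
\end{equation}

If $q_j\ne0$ for some $3\le j\le m-3$, then (\ref{cost}) gives $\rho_{j-1}\ge\frac{(m-1)(m-2)}6>\frac m2$. If $q_j\neq0$ for $j=2$ or $j=m-2$, then the two indices in (\ref{cost}) are different and $\sum\rho_i\ge\frac{m-1}2+1$. Both contradict (\ref{budget}). Hence $H^i(\cG(k))=0$ for $1\le i\le m-3$ and all $k$. As $g-1\le m-3$, the bundle $\cG$ splits by Evans--Griffith.
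\end{proof}

\section{\bf Varieties of small slope and their fibrations}

In this section $n\ge5$ is odd and $X$ is a Gorenstein canonical $n$-fold. The number $K_X^n$ is even. Indeed, Serre duality shows that the integer valued polynomial $\chi(kK_X)$ begins with $K_X^n\binom kn+\frac{n-2}2K_X^n\binom k{n-1}$.

Let $\Sigma$ be the canonical image of $X$, and put $d=\dim\Sigma$ and $N=p_g(X)-n-1$. The right hand side of (\ref{line}) equals $N+2+\frac Nn$. We will use the condition
\begin{equation}\label{small}
K_X^n<\frac{4N+6}3=\frac43(p_g(X)-n)+\frac23 .
\end{equation}
It holds whenever $X$ lies below the Noether line, or lies on it with $K_X^n>2$.

\begin{thm}\label{fib}
Assume (\ref{small}). Then $d<n$ and the following hold.
\begin{enumerate}
\item There are a small birational morphism $\hX\to X$ and a fibration $f\colon\hX\to B$ over a smooth curve such that $K_{\hX}$ is $f$-ample and all fibres are integral with $K^{n-1}=1$.
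\item $K_X^n\ge N+2+\frac Nn$, with equality if and only if $d=n-1$ and $B\cong\bP^1$.
\end{enumerate}
\end{thm}

\begin{proof}
Since $K_X^n\ge2$, we have $N\ge1$. If $d=n$, then $K_X^n\ge2(p_g(X)-n)=2N+2$ by Kobayashi \cite{Kob}, contrary to (\ref{small}). So $k:=n-1-d\ge0$. The codimension of $\Sigma$ is $c=N+1+k$, and its degree satisfies
\begin{equation}\label{deg}
\delta\ge c+1=N+2+k\ge3 .
\end{equation}

We write $L$ for the pullback of $K_X$ to any model. On the normalized blow-up $Y$ of the base ideal of $|K_X|$, write $L=M+Z$, where $M$ is pulled back from $\cO_\Sigma(1)$ and $Z$ is an effective Cartier divisor. Since $Y\to X\times\Sigma$ is finite, $L+M$ is ample. The numbers $s_i=L^{n-i}M^i$ satisfy
$$s_i-s_{i+1}=L^{n-1-i}M^iZ\ge0.$$
If $G$ is a general fibre of $Y\to\Sigma$, then $K_X^n\ge s_d=\delta\,(L^{n-d}\cdot G)$. By (\ref{small}) and (\ref{deg}), we get $L^{n-d}\cdot G=1$ and $\delta\le2c$. In particular $G$ is irreducible.

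\medskip\noindent{\it Step 1. We have $\delta<\frac{4c-1}3$.}

Otherwise (\ref{small}) forces $k=0$ and $K_X^n=\delta$. Then $L^{n-1-i}M^iZ=0$ for $i\le n-2$. As $L+M$ is ample, every component of $Z$ has positive intersection with $M^{n-1}$, so it dominates $\Sigma$. Since $Z\cdot G=1$, the divisor $Z$ is prime. It contains the exceptional locus of $Y\to X$, so $K_Y=L+aZ$ for an integer $a$.

Cut $Y$ by $n-2$ general hyperplanes of $\Sigma$. On the resulting normal surface, $Z$ cuts out an integral curve $D$ with $L\cdot D=0$, $M\cdot D=\delta$ and $D^2=-\delta$. By adjunction,
$$2p_a(D)-2=(n-3-a)\delta .$$
We have $h^0(D,M)\ge c+2$ and $\delta\le2c$. By Clifford's theorem $M|_D$ is nonspecial, so $p_a(D)\le\delta-c-1$. Hence $|2p_a(D)-2|<\delta$, which gives $a=n-3$. But then $\deg K_G=1+a=n-2$ is odd, a contradiction.

\medskip\noindent{\it Step 2. There are a smooth curve $B$ and a rank $d$ quotient bundle $V_0$ of $H^0(K_X)\otimes\cO_B$ such that $\bP(V_0)\to\Sigma$ is birational.}

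This is clear if $d=1$. For $d\ge2$ we use a well known argument (cf. \cite{Reid}). Take the minimal resolution of a general surface section of $\Sigma$, with canonical class $K$ and hyperplane class $H$. By Clifford's theorem as above, a general curve in $|H|$ has genus at most $\delta-c-1$. Thus $K\cdot H\le\delta-2c-4<0$. So the surface has Kodaira dimension $-\infty$, whence $K^2\le9$ and
$$(K+H)^2\le3\delta-4c+1<0 .$$
Therefore $K+H$ is negative on a $K$-negative extremal ray. The surface is not $\bP^2$, since $(K+H)^2<0$. The ray is not spanned by a $(-1)$-curve, since the resolution is minimal. So the surface is a $\bP^1$-bundle whose fibres are mapped to lines.

It follows that the lines of $\Sigma$ through a general point form a family of dimension at least $d-2$. So $\Sigma$ is covered by a family of lines of dimension at least $2d-3$. By a theorem of B. Segre (see \cite{Rog}), such a variety is a linear space, a quadric, or is swept out by a one-parameter family of $\bP^{d-1}$'s. As $\delta\ge3$, we are in the last case. Only one of these $\bP^{d-1}$'s passes through a general point, because a surface with two lines through its general point is a plane or a quadric. This proves Step 2.

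\medskip
Let $\hX$ be the normalized graph of $X\dashrightarrow B$, with projection $f$ and general fibre $F$. Then $F$ is irreducible and $L$ is $f$-ample. The image of $H^0(K_X)\otimes\cO_B$ in $f_*\cO(L)$ is $V_0$. Let $V$ be its saturation. Then $\deg V\ge\deg V_0=\delta$, and $V_b\to H^0(F_b,L)$ is injective for every $b\in B$.

\medskip\noindent{\it Step 3. We have $L^{n-1}\cdot F=1$.}

Work on a common resolution of $Y$ and $\hX$, and put $u_i=L^{n-1-i}M^iF$ for $0\le i\le d-1$. This sequence is nonincreasing, ends with $u_{d-1}=1$, and is log concave by the Khovanskii--Teissier inequalities. Suppose $u_0\ge2$. Then $d\ge2$, and log concavity gives $u_{d-2}\ge2$.

Let $\xi$ be the tautological class on $\bP(V_0)$. The pseudo-effective cone is spanned by $F$ and a class $\xi-\mu F$, and $\mu\le\delta$ since $\xi$ is nef. As $L-\mu F$ is pseudo-effective and $\mu\ge 0$, we get $K_X^n\ge\mu u_0\ge2\mu$. On the other hand, the cycle $L^{n-d}Z$ pushes forward to a pseudo-effective divisor class $\alpha\xi-\beta F$ on $\bP(V_0)$. Here $\alpha=u_{d-2}-u_{d-1}\ge1$ and $\beta\le\alpha\mu$. Therefore
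$$K_X^n-\delta\ge s_{d-1}-s_d=\alpha\delta-\beta\ge\delta-\mu .$$
Together these give $K_X^n\ge\max\{2\mu,2\delta-\mu\}\ge\frac43\delta$, contrary to (\ref{small}) and (\ref{deg}).

Thus every fibre of $f$ has degree one. It is a Cartier divisor on a normal variety, so it is integral.

\medskip\noindent{\it Step 4. The morphism $\hX\to X$ is small.}

Its fibres have dimension at most one, so an exceptional prime divisor $E$ would have a centre of codimension two. Cut by $n-2$ general very ample divisors of $X$. We obtain a normal surface $W$, birational over a surface with Du Val singularities, on which $E$ cuts out a nonempty reduced exceptional curve. The components of this curve are rational and dominate $B$. So $B=\bP^1$ and $V=\bigoplus\cO(a_i)$ with $a_1\ge\dots\ge a_d\ge0$.

The $i$-th summand gives a divisor $D_i\in|L-a_iF|$ containing no fibre. It is prime because $L^{n-2}FD_i=1$. If $a_i>0$, then $D_i$ is negative on the contracted curves, so $D_i=E$. The $D_i$ are distinct. Hence $a_1=\deg V\ge3$, and $E=D_1$ is Cartier and is the only exceptional divisor. Write $K_{\hX}=L+aE$ with $a\ge0$. For a connected component $D$ of $E|_W$, adjunction gives
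$$-2\le2p_a(D)-2=-(a+1)a_1(F\cdot D)\le-3,$$
which is absurd. So $K_{\hX}=L$, and $\hX$ has canonical singularities. In particular it is Cohen--Macaulay. This proves (1).

\medskip\noindent{\it Step 5. The relative base locus.}

Let $\Gamma$ be the zero scheme of $f^*V\to\cO(L)$. By Lemma \ref{cut}, it has codimension $d$ and is flat over $B$ with integral fibres. So it is an integral Gorenstein variety of dimension $k+1$, with
$$\omega_\Gamma=\cO_\Gamma((d+1)L-f^*\det V),\qquad L^kF\cdot\Gamma=1.$$
Put $\nu=L^{k+1}\cdot\Gamma$. Since $\Gamma\equiv L^d-(\deg V)L^{d-1}F$, we have
\begin{equation}\label{adj}
K_X^n=\deg V+\nu,\qquad (\omega_\Gamma+kL)\cdot L^k=n\nu-\deg V,
\end{equation}
the second intersection number being computed on $\Gamma$.

We claim that this number is at least $-2$. The conductor is effective, so it suffices to check this on a resolution $\Gamma'$ of $\Gamma$. If $\nu>0$, it is the nonnegativity of the sectional genus of a nef and big line bundle, proved by H\"oring \cite{Hoe}. If $\nu=0$, then $\Gamma'$ has a $k$-dimensional image in $X$, and $L^k$ is numerically a positive integral multiple of a general fibre $D$ of the Stein factorization. Since $L^kF=1$, we have $L^k\equiv D$, and the number is $\deg K_D\ge-2$.

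By (\ref{adj}) and (\ref{deg}) we conclude that
$$K_X^n\ge\deg V+\frac{\deg V-2}n\ge N+2+k+\frac{N+k}n .$$
Equality in (2) forces $k=0$. Then $\Gamma\cong B$, and equality also forces $\deg\omega_B=-2$. Conversely, suppose $k=0$ and $B=\bP^1$. Then $n\nu=\deg V-2$. Moreover $V$ is a sum of line bundles of nonnegative degree and $H^0(V)=H^0(K_X)$. So $\deg V=N+2$, and equality holds.
\end{proof}

In particular no Gorenstein canonical $n$-fold lies below the Noether line. We also obtain a gap above it.

\begin{cor}
If $h^1(\cO_X)=0$, the canonical image of $X$ has dimension $n-1$, and (\ref{small}) holds, then $X$ lies on the Noether line.
\end{cor}

\section{\bf The canonical family of curves of genus $(n+1)/2$}

Let $X$ lie on the Noether line with $K_X^n>2$. Keep the notation of Section 3 and put $m=n-1$. We have shown that $B=\bP^1$ and
$$V=\bigoplus_{i=1}^m\cO(a_i),\qquad a_i\ge0,\qquad \sum a_i=n\nu+2,\qquad \nu\ge1 .$$
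The base locus $\Gamma$ is a section of $f$ with $L\cdot\Gamma=\nu$. It is a smooth curve locally cut out by $m$ equations, so $\hX$ is smooth along it. Its conormal bundle is $V(-\nu)$.

Let $\tX$ be the blow-up of $\hX$ along $\Gamma$, and now let $Z$ denote its exceptional divisor. The bundle $V$ defines a morphism $\varphi\colon\tX\to\bP(V)$ with $L=\varphi^*\xi+Z$, which is birationally the canonical map. By Lemma \ref{cut}, $\varphi$ is flat and each fibre $C$ is an integral curve, cut out on some $F_b$ by a hyperplane of $V_b$. The divisor $Z$ is a section of $\varphi$ and meets $C$ at a smooth point $P$. Put $\psi=\xi-\nu F$ and $\Theta=L-\nu F$. Then
\begin{equation}\label{classes}
Z|_Z=-\psi,\qquad \Theta=\varphi^*\psi+Z,\qquad K_{\tX}=\varphi^*\xi+mZ .
\end{equation}
So $\omega_C=\cO_C(mP)$, and $C$ has arithmetic genus $\frac{n+1}2$. By Riemann--Roch, the Weierstrass semigroup of $(C,P)$ is symmetric with Frobenius number $n$.

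\begin{lem}\label{const}
All the pointed curves $(C,P)$ have the same Weierstrass semigroup $S$.
\end{lem}

\begin{proof}
For $k\ge1$ the sheaves $R^if_*\cO(kL)$ are locally free. This follows from relative Kawamata--Viehweg vanishing if $k\ge2$, and from Koll\'ar's theorem if $k=1$. So $h^i(F_b,kL)$ is independent of $b$ for $k\ge1$. Since $\omega_{F_b}=\cO(L)$, the same holds for all $k$ by duality.

Theorem \ref{van} applies to a general fibre. Thus $H^i(F_b,kL)=0$ for $0<i<m$, all $k$ and all $b$. Restricting successively to the $m-1$ sections which define $C$, we get
$$\sum_kh^0(C,kP)\,T^k=(1-T)^{m-1}\sum_kh^0(F_b,kL)\,T^k .$$
The right hand side does not depend on $C$.
\end{proof}

By Lemma \ref{const} and Grauert's theorem, the sheaves $\mathcal B_j=\varphi_*\cO(jZ)$ are locally free and commute with base change. The quotient $\mathcal B_j/\mathcal B_{j-1}$ is $\cO(-j\psi)$ if $j\in S$, and zero otherwise. We split this filtration by normalizing a formal parameter, in the spirit of Polishchuk \cite{Pol}.

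\begin{lem}\label{split}
For each $s\in S$, the surjection $\mathcal B_s\to\cO(-s\psi)$ splits.
\end{lem}

\begin{proof}
By (\ref{classes}), locally on $\bP(V)$ there is a section $\eta$ of $\omega_{\tX/\bP(V)}$ with divisor $mZ$. It is unique up to a unit on the base. Choose a formal parameter $v$ along $Z$ and rescale so that $\eta=(1+O(v))v^m\,dv$. Then
$$z=\Big((m+1)\int_0^v\eta\Big)^{1/(m+1)}=v+O(v^2)$$
is a formal parameter with $\eta=z^m\,dz$. If $z'$ is another parameter obtained in this way, then $(z'/z)^{m+1}$ is a unit on the base, and hence so is $z'/z$.

We may therefore define $\mathcal Y_s\subset\mathcal B_s$ globally by requiring the Laurent coefficient of $z^{-s'}$ to vanish for every $s'\in S$ with $s'<s$. These coefficients are local coordinates on the bundle $\mathcal B_{s-1}$. So $\mathcal B_s=\mathcal B_{s-1}\oplus\mathcal Y_s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
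For $X$ as above, consider the bigraded rings
$$R=\bigoplus_{j\ge0,\ i\in\mathbb Z}H^0(\hX,j\Theta+iF),\qquad A=\bigoplus_{j\ge0,\ i\in\mathbb Z}H^0(\bP(V),j\psi+iF).$$
The second is the polynomial ring of Definition \ref{def}, where $x_i$ corresponds to the summand $\cO(a_i)$ of $V$. We view $x_i$ as a section of $L-a_iF$, which makes $R$ an $A$-algebra.

For each $s\in S$, Lemma \ref{split} gives an element $\sigma_s\in R_{(s,0)}$ which vanishes nowhere on $\Gamma$. Fix a trivialization of $\Theta|_\Gamma$ and scale so that $\sigma_s|_\Gamma=1$. By (\ref{classes}),
$$\varphi_*\cO(j\Theta+iF)=\bigoplus_{s\in S,\ s\le j}\cO((j-s)\psi+iF)\,\sigma_s .$$
So $R$ is a free $A$-module with basis $(\sigma_s)_{s\in S}$. Expand $\sigma_s\sigma_{s'}$ in this basis. The coefficient of $\sigma_{s+s'}$ is a constant and all other coefficients lie in the ideal $(x)=(x_1,\dots,x_m)$. Restriction to $\Gamma$ shows that the constant is $1$. Hence
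$$R/(x)R=\bC[t_0,t_1]\otimes\bC[S].$$

We now apply Nakayama's lemma with respect to the first grading. The map $A[y]\to R$ given by $y_j\mapsto\sigma_{w_j}$ is surjective. Let $I$ be its kernel. Since $R$ is free over $A$, the module $I/(x)I$ is the ideal $(h_1,\dots,h_l)$ of $\bC[t,y]$. So $I$ is generated by bihomogeneous lifts $h_k+p_k$, and $R$ is an $S$-algebra. As $\Theta$ is $f$-ample and $K_{\hX}=\Theta+\nu F$, we have $\hX=\hX(R)$ and $X=X(R)$.

Conversely, let $R$ be any $S$-algebra. The sequence $t,x$ is regular on $R$ with quotient $\bC[S]$, which is Gorenstein with canonical module $\bC[S](n)$. A suitable combination of the two gradings is positive. It follows that $R$ is free over $A$, with one basis element $\sigma_s$ of degree $(s,0)$ for each $s\in S$. It also follows that $R$ is Gorenstein of dimension $n+2$, with
$$\omega_R=R\Big((n,0)-(0,2)-\sum_i(1,\nu-a_i)\Big)=R(1,\nu).$$
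The scheme $\hX=\hX(R)$ is the quotient by $(\bC^*)^2$ of the open set $\{t\ne0,\ (x,y)\ne0\}$ of $\operatorname{Spec}R$. The action is free there: at a point with $x=0$ all the $y_j$ are nonzero, and $\gcd(w_j)=1$. The complement has codimension at least two. So the sheaves $\cO(j,i)$ are invertible, $H^0(\hX,\cO(j,i))=R_{(j,i)}$, and $\omega_{\hX}=\cO(1,\nu)$. In particular,
$$h^0(K_{\hX})=\sum(a_i+1)=n\nu+n+1.$$
The pluricanonical sections $x_it_0^{a_i}$, $x_it_1^{a_i}$, $y_jt_0^{w_j\nu}$, $y_jt_1^{w_j\nu}$ have no common zero, so $K_{\hX}$ is semiample. The divisors $(x_i=0)\in|K_{\hX}-a_iF|$ cut out a section $\Gamma$ on which $\cO(1,0)$ is trivial. Intersecting $\Gamma$ with $F$ and with $K_{\hX}$ gives $K_{\hX}^{n-1}F=1$ and
$$K_{\hX}^n=\sum a_i+\nu=(n+1)\nu+2.$$
If $\hX$ has canonical singularities, then $X(R)$ is its canonical model. It is Gorenstein by the base point free theorem, and it lies on the Noether line.

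Finally, counting the monomials $\sigma_sx^\alpha t^\beta$ of degree $(k,k\nu)$ gives
$$h^0(kK_{X(R)})=\sum_{s\in S,\ s\le k}\ \sum_{|\alpha|=k-s}\Big(1+s\nu+\sum_i\alpha_ia_i\Big).$$
By symmetry the inner sum depends on the $a_i$ only through $\sum a_i=n\nu+2$. For $s=k$ it equals $1+k\nu\ne0$. So the plurigenera determine $\nu$ and then, by induction on $k$, whether $k\in S$. In particular, the semigroup used to define $X(R)$ agrees with the Weierstrass semigroup found in the first half of the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exist}]
Choose all $a_i\ge\nu$, which is possible since $\sum(a_i-\nu)=\nu+2$. For $j>0$, the space $A_{(j,0)}$ then has no common zero on $\{t\ne0,\ x\ne0\}$. Take general elements $p_k\in A_{(d_k,0)}$. On $\{t\ne0,\ x\ne0\}$ the map $(t,x,y,p)\mapsto(h_k(y)+p_k(t,x))_k$ is a submersion. By generic smoothness, $\hX(R)$ is smooth away from $\Gamma$. It is also smooth along $\Gamma$, which is a smooth curve cut out by $n-1$ equations. The divisor $K_{\hX}-F$ is $f$-ample, and it is semiample because $a_i\ge\nu\ge1$. So $K_{\hX}$ is ample and $X(R)=\hX(R)$ is smooth.

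The semigroup $\langle2,n+2\rangle$ is a complete intersection with Frobenius number $n$. For $1\le j\le\frac{n-1}6$, put $w=n-4j+2$ and consider $\langle4,4j+2,w\rangle$. Its ring is defined by
$$y_2^2=y_1^{2j+1},\qquad y_3^2=y_2y_1^{(w-2j-1)/2},$$
since the quotient by these equations has the basis $1,y_2,y_3,y_2y_3$ over $\bC[y_1]$, with degrees distinct modulo $4$. Its Frobenius number is $(4j+2)+w-4=n$. These semigroups are pairwise distinct. By Theorem \ref{main} and Kodaira vanishing, the corresponding manifolds have different polynomials $\chi(kK)$. So no two of them are deformation equivalent.
\end{proof}

\begin{proof}[Proof of Corollary \ref{low}]
The symmetric semigroups with Frobenius number $5$ are $\langle2,7\rangle$ and $\langle3,4\rangle$. For $7$ they are $\langle2,9\rangle$, $\langle3,5\rangle$ and $\langle4,5,6\rangle$. For $9$ they are $\langle2,11\rangle$, $\langle4,6,7\rangle$ and $\langle5,6,7,8\rangle$. All but the last are complete intersections of the listed degrees. If $X$ is smooth, the small morphism $\hX\to X$ is an isomorphism. By Theorems \ref{main} and \ref{exist}, only $S=\langle5,6,7,8\rangle$ remains to be discussed.

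The ring $\bC[S]$ is Gorenstein of codimension three, with five equations of degrees $12,\dots,16$. By Buchsbaum--Eisenbud \cite{BE}, they are the $4\times4$ Pfaffians of a $5\times5$ skew matrix whose entries have degrees $35-d_i-d_j>0$. The ring of a fibre $F\subset\bP(1^8,5,6,7,8)$ has the same graded Betti numbers, so it has the same description. The ten entries have a common zero in this $11$-dimensional space, and $F$ is singular there. So $X$ cannot be smooth.

To see that $S$ occurs, take $a_i\ge\nu$ and add to each entry of the matrix for $\bC[S]$ a general element of $A_{(35-d_i-d_j,0)}$, keeping the matrix skew. The Pfaffian resolution lifts, so we obtain an $S$-algebra. As in the preceding proof, over $\{t\ne0,\ x\ne0\}$ the total space of this family is smooth over the affine cone on $\operatorname{Gr}(2,5)$. That cone has canonical singularities, hence so does a general member of the family. Along $\Gamma$ it is smooth as before.
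\end{proof}

In the smooth case, one question separates Theorems \ref{main} and \ref{exist} from a list of semigroups in every odd dimension.

\begin{op}
Let $X$ be a canonically polarized manifold of odd dimension $n\ge11$ on the Noether line, with $K_X^n>2$. Is its semigroup a complete intersection?
\end{op}

The codimension of $X$ in its weighted projective bundle is at most $\frac{n-3}2$. So this is a weighted analogue of Hartshorne's conjecture on complete intersections.

\end{document}
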